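\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
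\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{Exact quantisation and reduction for proper actions on $\Spinc$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hochs and Mathai proved that $\Spinc$-quantisation commutes with reduction at zero for proper actions of unimodular Lie groups, after twisting by a large power of the determinant line bundle. We prove an exact formula, for every such group and every $\Spinc$-structure. The invariant index is the quantisation of a single reduced space, for a momentum map shifted by that of the projective space of the Lie algebra. Singular values and twisting bundles are allowed. For reductive groups with Abelian generic stabilisers, one can shift by the $\rho$-orbit of the compact real form instead. We also prove Landsman's conjecture, without tensor powers, for all cocompact Hamiltonian actions with nonempty reduced space, and find the connected groups for which it fails when that space is empty. The non-cocompact version, conjectured by Hochs and Mathai, is false.
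\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{HM}, Hochs and Mathai studied the \emph{quantisation commutes with reduction} principle for a proper action of a unimodular Lie group $G$ on a $\Spinc$-manifold $M$. Their result on reduction at zero is asymptotic: it holds after twisting by a sufficiently high power of the determinant line bundle. In this paper we compute the invariant index without this twist, and with no further condition on $G$. The same method decides the conjectures of Landsman \cite{HL,Landsman} and of Hochs and Mathai \cite{HM1} on Hamiltonian actions, which for general groups were also known only asymptotically.

\subsection*{The compact case}

Let a compact, connected group $K$ act on a compact $\Spinc$-manifold $M$, with momentum map $\mu$. If the generic infinitesimal stabiliser is Abelian, then Paradan and Vergne \cite{PV} proved that
\begin{equation}\label{eq PV}
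Q(M)^K=Q\bigl(\mu^{-1}(K\cdot\rho)/K\bigr),
\end{equation}
where $\rho$ is half the sum of the positive roots. For other stabilisers, several orbits may contribute. So an exact formula must involve a shift, and the problem is to find one that makes sense for an arbitrary Lie group.

\subsection*{The non-cocompact case}

Let $L$ be the determinant line bundle, $E\to M$ an equivariant vector bundle, and $M_0=\mu^{-1}(0)/G$. Theorems 6.8 and 6.12 in \cite{HM} state that
\begin{equation}\label{eq asympt}
Q(M,E\otimes L^p)^G=Q(M_0,E\otimes L^p)
\end{equation}
for large $p$. It is assumed there that the vector field induced by $\mu$ has a cocompact zero set, that $0$ satisfies a regularity condition, and that $G$ acts freely on $\mu^{-1}(0)$. A version for Callias-type operators, again asymptotic, is in \cite{GHM}.

The closest exact result is Theorem 2.13 of Hochs and Song \cite{HS3}, which expresses $Q(M)^G$ as a linear combination of quantisations of reduced spaces. There $G$ is reductive, with a maximal compact subgroup $K$ such that $G/K$ is even-dimensional and equivariantly $\mathrm{Spin}$. Furthermore, $\mu$ is $G$-proper and maps a global slice into $\kk^*$. If $G$ is noncompact, the last condition excludes the standard momentum map on $T^*G$, and indeed every momentum map that attains $0$ as a regular value.

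Our main result, Theorem \ref{thm main}, is the equality
\begin{equation}\label{eq main intro}
Q(M,E)^G=Q(\hM_0).
\end{equation}
If $E$ is the trivial line bundle, then $\hM=M\times\PP(\kg_\C)$, and $\hM_0$ is its reduced space at zero for the sum of $\mu$ and a Fubini--Study momentum map. The group may be any unimodular Lie group, possibly with infinitely many components. No regularity or freeness is needed. The only assumption is a condition at infinity, which can always be arranged in the setting of \cite{HM}. For reductive groups, Theorem \ref{thm reductive} gives the direct analogue of \eqref{eq PV}, with $K\cdot\rho$ replaced by the $\rho$-orbit of the compact real form. Theorem \ref{thm no shift} gives an explicit range of $p$ for \eqref{eq asympt}, and characterises the groups for which no shift is ever needed.

\subsection*{The cocompact case}

Let $(M,\omega)$ be a prequantised, proper Hamiltonian $G$-manifold with $M/G$ compact. Landsman's conjecture is the equality
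\begin{equation}\label{eq Landsman}
Q(M,\omega)^G=Q(M_0,\omega_0).
\end{equation}
Hochs and Landsman \cite{HL} proved it for a class of groups with a discrete, cocompact normal subgroup. Mathai and Zhang \cite{MZ} proved it if $\kg$ has an $\Ad(G)$-invariant inner product, and in general after replacing $\omega$ by a large multiple. Theorem \ref{thm Landsman} states that \eqref{eq Landsman} holds for every unimodular $G$ if $M_0\neq\emptyset$. The reason is a rigidity result, Theorem \ref{thm rigid}: these hypotheses force the identity component of $G$ to be compact. If $M_0=\emptyset$, then \eqref{eq Landsman} can fail. Among connected groups, this happens exactly for the noncompact reductive ones with a compact Cartan subgroup.

\subsection*{Applications and examples}

Conjecture 1.2 in \cite{HM1} extends \eqref{eq Landsman} to non-cocompact actions. Theorem \ref{thm counter} gives a connected counterexample for $\mathrm{SL}(2,\R)$, in which $M_0$ is a point and the invariant index is $2$.

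\subsection*{Outline of this paper}

Sections \ref{sec index} and \ref{sec reduced} define the two sides of \eqref{eq main intro}. The $\Spinc$-results are stated in Section \ref{sec results}, and proved in Sections \ref{sec loc} and \ref{sec flag}. The results on cocompact actions are stated in Section \ref{sec cocpt}, and proved in Section \ref{sec cocpt proofs}. Section \ref{sec examples} contains the counterexamples.

We use the deformation of Tian and Zhang \cite{TZ}, and the invariant index of \cite{Braverman,HM1,MZ}. The function $\dd$ in Section \ref{sec index} extends a function that Paradan and Vergne \cite{PV} use for momentum maps of compact groups. The analytic point is that it controls the index for every group and every equivariant map $M\to\kg$, once the orbits are shrunk by Cheeger's deformation \cite{Cheeger}. We can then apply a shifting trick. For compact groups and proper momentum maps, this was done in \cite{HS1,MaZhang}.

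\subsection*{Notation and conventions}

Throughout, $G$ is a unimodular Lie group of dimension $n$, with identity component $G^0$. It acts properly on an even-dimensional manifold $M$. Subsets, functions, maps, bundles, metrics and connections on $G$-manifolds are invariant or equivariant, with the exception of slices and cutoff functions. A subset is \emph{cocompact} if its image in $M/G$ is compact.

For a function $u$ we write $\int_{M/G}u=\int_M\chi^2u$, where $\chi$ is a smooth cutoff function, so $\int_G\chi(gm)^2\,dg=1$. By unimodularity, $\int_{M/G}\dv w=0$ for vector fields $w$ with cocompact support. This integral defines the Hilbert space of invariant, transversally $L^2$-sections used in \cite{HM}. All operators act on invariant sections.

Suppose an element $\beta$ of the Lie algebra of a compact group acts on $V$. If $V$ is complex, its \emph{weights} are the eigenvalues of $-i\beta$. If $V$ is real, then $\tau(\beta|V)$ is the sum of the positive weights on $V_\C$.

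\part{Preliminaries}

\section{Dirac operators and the invariant index}\label{sec index}

\subsection{Momentum maps}

For $X\in\kg$, let $X^M$ be the vector field generated by $\exp(tX)$. For a Hermitian bundle $E$ with a Hermitian connection, define $\mu^E$ by
\[
i\mu^E_X=\nabla^E_{X^M}-\cL_X .
\]
If $X\in\kg_m$, then $i\mu^E_X(m)$ is the action of $X$ on $E_m$. If $E$ is a line bundle with curvature $R^E$, then $i\,d\mu^E_X=R^E(\cdot,X^M)$ by Lemma 2.2 in \cite{HM}. So $\mu_X^E$ is critical at the zeros of $X^M$. Hence, if $\nu$ is a real linear combination of such maps, then $\kg_m=0$ at all regular points $m$ of $\nu$.

Fix a $\Spinc$-structure on $M$, with spinor bundle $\cS$ and determinant line bundle $L$, and a connection on $L$. Its \emph{momentum map} is $\mu:=\frac12\mu^L$, a positive multiple of the one used for non-cocompact actions in \cite{HM}. Let $D$ be the Dirac operator on $\cS\otimes E$. The Clifford action satisfies $c(w)^2=-|w|^2$. We drop $E$ from the notation if it is the trivial line bundle.

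Fix a metric on the $G$-vector bundle $\kg_M=M\times\kg$. For $\nu\colon M\to\kg^*$, let $\nu^\sharp\colon M\to\kg$ be the dual map.

\subsection{The invariant index}

For a smooth map $\psi\colon M\to\kg$, let $v_\psi$ be the vector field $m\mapsto\psi(m)^M_m$, and let $Z_\psi$ be its zero set. For $\beta\in\kg_m$, let $\lambda_E(m,\beta)$ be the lowest weight of $\beta$ on $E_m$, and set
\begin{equation}\label{eq d}
\dd(m,\beta):=\langle\mu(m),\beta\rangle+\lambda_E(m,\beta)+\tfrac12\tau(\beta|T_mM)-\tau(\beta|\kg).
\end{equation}
This number is independent of metrics and connections. It is continuous on $\{(m,\beta);\ \beta\in\kg_m\}$.

\begin{definition}
The set of \emph{essential zeros} of $v_\psi$ is
\[
B_\psi:=\{m\in Z_\psi;\ \dd(m,\psi(m))\le0\}.
\]
\end{definition}

This set is closed and contains $\psi^{-1}(0)$. We say that a statement holds \emph{for small $h$} if there is a positive continuous function $\delta$ such that it holds for all smooth $h>0$ with $h+|dh|\le\delta$. These functions $h$ form a convex set. One obtains examples from a partition of unity by taking small positive coefficients. In this way, $h$ can be made equal to any small enough constant on a given cocompact set.

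An operator is of \emph{Dirac type} if it is odd and symmetric, and differs by a bundle endomorphism from the Dirac operator of a complete metric. The usual cutoff argument shows that it is essentially self-adjoint on sections with cocompact support.

\begin{proposition}\label{prop index}
Suppose $B_\psi$ is cocompact. There is a nonempty class of complete metrics, called adapted, for which
\[
D+ih^{-2}c(v_\psi)
\]
is Fredholm for small $h$. If $Z_\psi$ is cocompact, all complete metrics are adapted. The index $\ind(M,E,\psi)$ of this operator is independent of the adapted metric, the connections and $h$. It has the following properties.
\begin{enumerate}
\item[(a)] It is constant along a smooth homotopy $\psi_r$ for which all $B_{\psi_r}$ lie in one cocompact set.
\item[(b)] It equals $\ind(U,E,\psi)$ for every open set $U\supset B_\psi$. It is zero if $B_\psi=\emptyset$.
\item[(c)] Suppose that $|v_\psi|$ is proper on $M/G$, and that $P_0$ is an operator of Dirac type whose anticommutator with $c(v_\psi)$ is bounded. Then $\ind(M,E,\psi)$ is the index of $P_0+ic(v_\psi)$.
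\end{enumerate}
\end{proposition}

This will be proved in Section \ref{sec loc}.

\begin{definition}
If $B_{\mu^\sharp}$ is cocompact, the \emph{invariant quantisation} is
\[
Q(M,E)^G:=\ind(M,E,\mu^\sharp).
\]
\end{definition}

If $Z_{\mu^\sharp}$ is cocompact, this is the index of \cite{Braverman,HM}. In \cite{HM}, the factor $h^{-2}$ is absorbed into the metric on $\kg_M$.

\section{Quantising reduced spaces}\label{sec reduced}

\subsection{The definition}

\begin{lemma}\label{lem tube}
Every subset $Y\subset M$ has an open neighbourhood $U$ with the following property. For each $m\in U$ there is a $y\in Y$ such that $\kg_m\subset\kg_y$, and each $\beta\in\kg_m$ has the same weights at $m$ and at $y$ on every equivariant vector bundle.
\end{lemma}
\begin{proof}
Take a union of linear tubes $G\times_{G_y}W$, with $y\in Y$. The compact stabiliser of $w\in W$ fixes the segment from $0$ to $w$, so its weights are constant along that segment.
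\end{proof}

Take $Y=\mu^{-1}(0)$. Then $\mu(m)$ annihilates $\kg_m$ for all $m\in U$. Hence
\begin{equation}\label{eq isolated}
Z_{\mu^\sharp}\cap U=\mu^{-1}(0)
\end{equation}
for every metric on $\kg_M$.

\begin{definition}\label{def QM0}
If $M_0=\mu^{-1}(0)/G$ is compact, set $Q(M_0,E):=\ind(U,E,\mu^\sharp)$.
\end{definition}

By Proposition \ref{prop index}, this depends neither on $U$ nor on the metric on $\kg_M$. For compact groups, such localised indices were introduced by Paradan \cite{Paradan}. The next two lemmas relate them to indices on orbifolds.

\subsection{Regular values and perturbations}

Let $0$ be a regular value of a map $\nu\colon M\to\kg^*$. Suppose that $Y=\nu^{-1}(0)$ is cocompact, and that $G$ acts locally freely on it. Then $TM|_Y$ is the sum of the pullback of $T(Y/G)$, the orbit directions $\kg$, and the normal directions $\kg^*$. Identify $\kg\oplus\kg^*$ with $\kg_\C$ by $(X,\xi)\mapsto X+i\xi^\sharp$. Then $\cS|_Y$ is the tensor product of $\bigwedge\kg_\C$ and the pullback of a spinor bundle on the orbifold $Y/G$. This defines the \emph{induced} $\Spinc$-structure.

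\begin{lemma}\label{lem regular}
For small neighbourhoods $U$ of $Y$, the number $\ind(U,E,\nu^\sharp)$ is the index of the $\Spinc$-Dirac operator on $Y/G$, twisted by $(E|_Y)/G$.
\end{lemma}
\begin{proof}
This is the local computation of \cite{TZ,MZ}. By parts (a) and (b) of Proposition \ref{prop index}, we may replace $U$ by $Y\times\kg^*$ and $\nu$ by the projection. We may also assume that all bundles and the inner products on $\kg$ are pulled back from $Y$, and that these inner products induce the Haar measure. Invariant sections are then sections over the orbifold vector bundle $Y\times_G\kg^*\to Y/G$. Using connections, choose a metric that is the orthogonal sum of a metric on $Y/G$ and the inner products on $\kg$ and $\kg^*$.

Derivatives along orbits have order zero on invariant sections. So the sum $P_0$ of the horizontal Dirac operator and the Euclidean Dirac operator $D_{\kg^*}$ of the fibres is of Dirac type. It satisfies the hypothesis of part (c). The horizontal operator anticommutes with $D_{\kg^*}+ic(v_{\nu^\sharp})$. The square of the latter operator is $-\Delta+|\xi|^2+2j-n$ on $\bigwedge^j\kg_\C$. So its kernel is spanned by the Gaussian in degree zero, which is $\mathrm{O}(n)$-invariant. On this kernel, the horizontal operator is the twisted Dirac operator of $Y/G$.
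\end{proof}

\begin{lemma}\label{lem perturb}
Let $\nu_\varepsilon\colon M\to\kg^*$ depend smoothly on $\varepsilon$ in a vector space. Suppose that $Y=\nu_0^{-1}(0)$ is cocompact, and that $\dd(y,\beta)>0$ for all $y\in Y$ and $0\ne\beta\in\kg_y$. Then $Y$ has a neighbourhood $U$ such that, for small $\varepsilon$, the set $B_{\nu_\varepsilon^\sharp}\cap U$ equals $\nu_\varepsilon^{-1}(0)\cap U$ and is cocompact, and $\ind(U,E,\nu_\varepsilon^\sharp)$ is independent of $\varepsilon$.
\end{lemma}
\begin{proof}
Take $U$ as in Lemma \ref{lem tube}, with cocompact closure. Then $\dd(m,\beta)>0$ for $m\in U$ and $0\neq\beta\in\kg_m$. For small $\varepsilon$, the map $\nu_\varepsilon$ has no zeros in a fixed neighbourhood of $\partial U$. Now apply Proposition \ref{prop index}(a).
\end{proof}

\begin{remark}
Theorem 6.12 in \cite{HM} also allows certain critical values, called $\Spinc$-regular. At such values, the Dirac index of $M_0$ has to be replaced by Definition \ref{def QM0}. For example, if $G=M=\R^2$ and $L$ has the trivial connection, then $M_0$ is a point, while the invariant index is $1-1=0$ for all $p$.
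\end{remark}

\part{Non-cocompact actions}

\section{The results on non-cocompact actions}\label{sec results}

\subsection{The condition at infinity}

Fix a metric connection on $\kg_M$. Let $\mu^\kg$ be the map $\mu^E$ for the bundle $\kg_M\otimes\C$, and set $\kappa:=\|\mu^\kg\|+\|\mu^E\|$. Write $Z:=Z_{\mu^\sharp}$.

\begin{definition}\label{def tame}
The data are \emph{tame} if the connected components of $Z/G$ are compact, and the set $\{\|\mu\|\le C\kappa\}$ is cocompact for every $C>0$.
\end{definition}

For $\beta\in\kg_m$, we have
\begin{equation}\label{eq kappa}
\tau(\beta|\kg)\le n\kappa(m)|\beta|,\qquad \lambda_E(m,\beta)\ge-\kappa(m)|\beta|.
\end{equation}
So $B_{\mu^\sharp}\subset\{\|\mu\|\le(n+1)\kappa\}$, and $Q(M,E)^G$ is defined for tame data. If $M/G$ is compact, all data are tame.

If $G$ is almost connected, with maximal compact subgroup $K$, then $M=G\times_KN$ for a slice $N$, by Abels' theorem \cite{Abels}. In that case one can pull back the metric and the connection on $\kg_M$ from $G/K$.

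\begin{lemma}\label{lem tame}
\begin{enumerate}
\item[(a)] If $Z$ is cocompact, the data become tame after a change of the connection on $L$ outside a neighbourhood of $Z$. This does not change $Z$, $M_0$ or $Q(M,E)^G$.
\item[(b)] If $G$ is almost connected, $E$ is the trivial line bundle, and $\mu|_N\colon N\to\kg^*$ is proper, then the data are tame for the metric and connection on $\kg_M$ pulled back from $G/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $a\colon\kg_M\to TM$ be the infinitesimal action, and $v=v_{\mu^\sharp}$. Add the one-form $2iu(v,\cdot)$ to the connection, where $u\ge0$ vanishes near $Z$. This replaces $\mu^\sharp$ by $(1+ua^*a)\mu^\sharp$, and $v$ by $(1+uaa^*)v$. So their zero sets are unchanged, and the index is unchanged by Proposition \ref{prop index}(a). Outside $Z$, the new momentum map has norm at least $u|v|^2/\|\mu\|$. Choose $u$ such that this quantity, divided by $1+\kappa$, tends to infinity on $M/G$.

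(b) Here $\kappa$ is constant and $\|\mu\|$ is proper on $M/G$. So it is enough to show that $\|\mu\|$ is locally constant on $Z$. Let $x_0\in Z\cap N$, and let $x\in Z$ be a nearby point in a linear $K$-slice $W\subset N$ at $x_0$. The element $\beta_0=\mu^\sharp(x_0)$ is central in $\kk_{x_0}$, and $\beta=\mu^\sharp(x)\in\kk_{x_0}$ is close to it. Hence $\beta$ preserves $W=\ker\beta_0\oplus\beta_0W$, and is invertible on the second summand. Since $\beta x=0$, we get $\beta_0x=0$. So $\mu_\beta$ and $\mu_{\beta_0}$ are constant on the segment from $x_0$ to $x$, which gives $|\beta|^2=(\beta,\beta_0)=|\beta_0|^2$.
\end{proof}

Part (a) covers the setting of \cite{HM}. In part (b), $Z$ need not be cocompact.

\subsection{The exact formula}

For a Hermitian bundle $V$, let $\PP(V)$ be the bundle of its quotient lines, which we represent by unit vectors. Let $\mathcal O(1)$ be the tautological quotient. Write $\ell$ for the rank of $E$, and set
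\[
\hM:=\PP(\kg_M\otimes\C)\times_M\PP(E),
\]
omitting the first factor if $n=0$. Give $\hM$ the product of the $\Spinc$-structure of $M$ and the complex structure of the fibres, twisted by the bundle $\mathcal O(1)$ of the second factor. The vertical anticanonical bundle of $\PP(V)$ is $\mathcal O(\operatorname{rank}V)\otimes(\det V)^{-1}$, and $\tr\mu^\kg=0$. So for the induced connection, the momentum map of $\hM$ is
\begin{equation}\label{eq mu hat}
\widehat\mu_X(m,[z],[e])=\mu_X(m)+\frac n2\bigl(\mu^\kg_Xz,z\bigr)
+\Bigl(1+\frac\ell2\Bigr)\bigl(\mu^E_Xe,e\bigr)-\frac12\tr\mu^E_X .
\end{equation}

\begin{theorem}[$\Spinc$-quantisation commutes with reduction; exact version]\label{thm main}
Let $G$ be any unimodular Lie group, and suppose the data are tame. Then $\hM_0=\widehat\mu^{-1}(0)/G$ is compact, and
\[
Q(M,E)^G=Q(\hM_0).
\]
If $0$ is a regular value of $\widehat\mu$, this is the index of the $\Spinc$-Dirac operator on the orbifold $\hM_0$. If $\kg$ acts faithfully on each component of $M$, then, whether or not $0$ is regular, it is the index of the $\Spinc$-Dirac operator on the compact orbifold $\hM_\varepsilon$ of Subsection \ref{sec proof main}, for almost all small $\varepsilon$.
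\end{theorem}

\subsection{$\rho$-shifts for reductive groups}

Let $G$ be a connected, linear reductive group, with Cartan decomposition $\kg=\kk\oplus\kp$. Write $M=G\times_KN$. Identify $\kg$ with the compact real form $\ku=\kk\oplus i\kp$ by the $K$-equivariant linear map $X+Y\mapsto X+iY$. An invariant inner product on $\ku$ then defines a metric on $\kg_M$. Let $\Omega_\varepsilon\subset\ku^*\cong\kg^*$ be the coadjoint orbit of $\ku$ through $\rho+\varepsilon$. Here $\rho$ is half the sum of the positive roots of $\ku$, and $\varepsilon$ lies in the dual of the Cartan subalgebra. Write $\Omega=\Omega_0$, and
\[
M_{\Omega_\varepsilon}:=\bigl(N\cap\mu^{-1}(\Omega_\varepsilon)\bigr)/K.
\]
In Subsection \ref{sec proof reductive}, we realise $M_\Omega$ as the reduced space at zero of $G\times_K(N\times\Omega)$. So $Q(M_\Omega)$ is given by Definition \ref{def QM0}.

\begin{theorem}\label{thm reductive}
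Suppose that $\mu|_N$ is proper, and that $\kg_m$ is Abelian on a dense subset of $M$. Then
\[
Q(M)^G=Q(M_\Omega).
\]
If $\kg_m=0$ on a dense subset, this is the index of the $\Spinc$-Dirac operator on the compact orbifold $M_{\Omega_\varepsilon}$, for almost all small $\varepsilon$.
\end{theorem}

If $G$ is compact, then $\Omega=K\cdot\rho$, as in \eqref{eq PV}. For $\mathrm{SL}(2,\R)$, the set $\Omega$ is a sphere around the origin, and meets elliptic, nilpotent and hyperbolic orbits. Under the assumption $\mu(N)\subset\kk^*$ of \cite{HS3}, only its two poles play a role.

\subsection{Reduction without a shift}

\begin{theorem}\label{thm no shift}
\begin{enumerate}
\item[(a)] Suppose $B_{\mu^\sharp}$ is cocompact. Then \eqref{eq asympt} holds for every integer $p\geq0$ such that
\begin{equation}\label{eq threshold}
2p\|\mu(m)\|^2+\dd(m,\mu^\sharp(m))>0\qquad\text{for all }m\in Z\setminus\mu^{-1}(0).
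\end{equation}
All large $p$ satisfy this condition.
\item[(b)] The equality $Q(M)^G=Q(M_0)$ holds for all tame $\Spinc$-manifolds $M$ if and only if every circle subgroup of $G$ is central in $G^0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Twisting by $L^p$ adds $2p\|\mu\|^2$ to $\dd(m,\mu^\sharp(m))$. So \eqref{eq threshold} says that the set of essential zeros becomes $\mu^{-1}(0)$, and Proposition \ref{prop index}(b) applies. The set $B_{\mu^\sharp}\setminus\mu^{-1}(0)$ is cocompact by \eqref{eq isolated}, so \eqref{eq threshold} holds for large $p$.

If all circles are central in $G^0$, then so are all compact, connected subgroups. Then $\tau(\beta|\kg)=0$ for $\beta\in\kg_m$, and \eqref{eq threshold} holds for $p=0$ and trivial $E$. The converse is proved in Subsection \ref{sec shift needed}.
\end{proof}

\section{Localisation estimates}\label{sec loc}

In this section we prove Proposition \ref{prop index}. We write $v=v_\psi$.

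\subsection{Coercive families}

For an operator $P$ of Dirac type and a continuous function $V$, we write $P^2\ge V$ if $\|Ps\|^2\ge\int_{M/G}V|s|^2$ for all smooth $s$ with cocompact support. A family is \emph{coercive} if its members satisfy this with a single $V$, and $V\ge1$ outside a cocompact set. If the metric varies, we identify tangent bundles by positive square roots, and Hilbert spaces by square roots of volume densities.

\begin{lemma}\label{lem coercive}
The members of a smooth, coercive family $(P_r)_{r\in[0,1]}$ are Fredholm, and have the same index.
\end{lemma}
\begin{proof}
There are a cocompact set $Y$ and a constant $C$ with
\begin{equation}\label{eq coercive}
\|s\|^2\le\|P_rs\|^2+C\bigl\|s|_Y\bigr\|^2 .
\end{equation}
By elliptic estimates and Rellich's lemma, $P_r^2$ has discrete spectrum in $[0,1)$.

Fix $r_0$. We claim that, for some $\lambda\in(0,1)$ and all $r$ near $r_0$, one has $\|P_rs\|\ge\lambda\|s\|$ whenever $s\perp\ker P_{r_0}$. If not, there are $r_k\to r_0$ and unit vectors $s_k\perp\ker P_{r_0}$ with $P_{r_k}s_k\to0$. A subsequence converges weakly, and in $L^2$ on cocompact sets. The limit lies in $\ker P_{r_0}$ and is orthogonal to it, so it is zero. This contradicts \eqref{eq coercive}.

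So in each parity, $P_r^2$ has at most $\dim\ker P_{r_0}^\pm$ eigenvalues below $\lambda^2$. For $r$ near $r_0$ it has at least that many, because $\ker P_{r_0}$ can be approximated in the graph norm by sections with cocompact support. Nonzero eigenvalues occur equally often in both parities, so the index is locally constant.
\end{proof}

\subsection{Choosing the metric}

Let $m\in Z_\psi$ and $\beta=\psi(m)$. Let $W_m$ be the orthogonal complement of $\kg\cdot m$ in $T_mM$. By equivariance, $\beta$ is fixed by $G_m$, so
\begin{equation}\label{eq tau split}
\tau(\beta|T_mM)=\tau(\beta|\kg)+\tau(\beta|W_m).
\end{equation}
The derivative $(\nabla v)_m$ vanishes on $\kg\cdot m$. On $W_m$ it equals $\beta+A_m$, where
\[
A_m\colon W_m\to\kg\cdot m,\qquad A_mw=\bigl(d_m\psi(w)\bigr)^M_m .
\]
Let $U\supset B_\psi$ be open, with cocompact closure. A complete metric is \emph{adapted outside $U$} if
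\begin{equation}\label{eq adapted}
\dim(M)\,\|A_m\|<2\,\dd(m,\psi(m))\qquad\text{for all }m\in Z_\psi\setminus U.
\end{equation}
It is \emph{adapted} if this holds for some such $U$. If $Z_\psi$ is cocompact, this is no condition.

Given a complete metric $g$ and a smooth function $u\ge0$, define Cheeger's deformation $g^u$ by
\[
|\alpha|^2_{g^u}=|\alpha|_g^2+u|a^*\alpha|^2,\qquad\alpha\in T^*M,
\]
where $a\colon\kg_M\to TM$ is the infinitesimal action. This does not change $W_m$, the metric on $W_m$, or the norms of differentials of invariant functions. An invariant metric is complete if and only if some smooth function that is proper on $M/G$ has bounded differential. So $g^u$ is complete. We have $g^u\le g$, and $a$ has norm at most $u^{-1/2}$ for $g^u$. Hence
\begin{equation}\label{eq Cheeger}
\|A_m\|_{g^u}\le\min\bigl(\|A_m\|_g,\ u^{-1/2}\|d_m\psi\|_g\bigr).
\end{equation}
So $g^u$ is adapted outside $U$ once $u$ exceeds a suitable continuous function. That function can be chosen uniformly for a family $(g_r,\psi_r)_{r\in[0,1]}$ with all $B_{\psi_r}\subset U$.

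\subsection{The main estimate}

\begin{lemma}\label{lem estimate}
Suppose the metric is adapted outside $U$. Then there is a continuous function $V$, positive on $M\setminus U$, such that for small $h$,
\[
\bigl(D+ih^{-2}c(v)\bigr)^2\ge h^{-2}V .
\]
The same holds with any fixed operator of Dirac type in place of $D$. It also holds uniformly for smooth families over $[0,1]$ that are adapted outside $U$.
\end{lemma}
\begin{proof}
For any vector field $w$ and function $f$, the Lichnerowicz formula gives
\begin{equation}\label{eq Bochner}
\begin{split}
(D+ifc(w))^2={}&\nabla^*\nabla+\mathcal R+f^2|w|^2+ic(df)c(w)\\
&+if\sum_jc(e_j)c(\nabla_{e_j}w)-2if\nabla_w .
\end{split}
\end{equation}
Here $\mathcal R$ is an endomorphism, and $\{e_j\}$ is an orthonormal frame. On invariant sections, $\nabla_v=i\mu^{\cS\otimes E}_\psi$. So for $w=v$, the second line is $f$ times an endomorphism. Let $b_0$ be the lowest eigenvalue of its self-adjoint part.

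We estimate $b_0$ at $m\in Z_\psi$, with $\beta=\psi(m)$. A skew endomorphism $S$ of $T_mM$ acts on spinors by $\sigma(S)=\frac14\sum_jc(e_j)c(Se_j)$, which has norm $\frac12\tau(S|T_mM)$. Let $\beta'$ and $\beta''$ be the actions of $\beta$ on $W_m$ and $\kg\cdot m$. Then $\beta$ acts on $\cS_m\otimes E_m$ by $\sigma(\beta')+\sigma(\beta'')+i\mu_\beta+i\mu^E_\beta$. The sum $i\sum_jc(e_j)c(\nabla_{e_j}v)$ equals $4i\sigma(\beta')$, up to a term of norm at most $\dim(M)\|A_m\|$. Up to that term, the endomorphism is $2i\sigma(\beta')-2i\sigma(\beta'')+2\mu_\beta+2\mu_\beta^E$. Therefore
\[
b_0(m)\ge2\langle\mu(m),\beta\rangle+2\lambda_E(m,\beta)-\tau(\beta|T_mM)-\dim(M)\|A_m\|.
\]
By \eqref{eq tau split} and \eqref{eq adapted}, it follows that
\begin{equation}\label{eq b0}
b_0(m)+2\tau(\beta|W_m)>0\qquad\text{for }m\in Z_\psi\setminus U.
\end{equation}

The term $2\tau(\beta|W_m)$ will come from $\nabla^*\nabla$. Let $R_m$ be $|\beta'|(\beta')^{-1}$ on the range of $\beta'$, and zero on its orthogonal complement. Then $R_m$ is $G_m$-invariant, $\|R_m\|\le1$, and $\tr(R_m\nabla v)=2\tau(\beta|W_m)$. Multiply $R_m$ by a constant slightly less than $1$, and extend it to a small tube around $G\cdot m$. At zeros of $v$, the expression $\dv(Rv)=\tr(R\nabla v)$ is linear in the value of $R$. So by \eqref{eq b0}, a partition of unity gives a smooth endomorphism $R$ of $TM$, with $\|R\|<1$ everywhere, such that
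\[
b:=b_0+\dv(Rv)>0\qquad\text{on }Z_\psi\setminus U.
\]
Expanding $\|\nabla s+f(Rv,\cdot)\otimes s\|^2\ge0$ and integrating by parts, we get
\[
\|\nabla s\|^2\ge\int_{M/G}\bigl(\dv(fRv)-f^2|Rv|^2\bigr)|s|^2.
\]
Set $\theta=1-\|R\|^2>0$. With \eqref{eq Bochner}, this gives
\[
(D+ifc(v))^2\ge\theta f^2|v|^2+fb-2|df||v|-\|\mathcal R\|.
\]
Now take $f=h^{-2}$. Then $2|df||v|\le\frac12\theta f^2|v|^2+8f|dh|^2/\theta$, so the right hand side is at least
\[
h^{-2}\Bigl(\frac{\theta|v|^2}{2h^2}+b-h^2\|\mathcal R\|-\frac{8|dh|^2}\theta\Bigr).
\]
Since $b>0$ on $Z_\psi\setminus U$, there are positive continuous functions $k$ and $\eta$ such that $V:=k|v|^2+b-\eta$ is positive on $M\setminus U$. For small $h$, the expression in brackets is at least $V$.

Adding a fixed endomorphism $T$ is harmless, since $\|(P+T)s\|^2\ge\frac12\|Ps\|^2-\|Ts\|^2$. For families, construct $R$ over $M\times[0,1]$, and take the minimum of $V$ over the parameter.
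\end{proof}

\subsection{Proof of Proposition \ref{prop index}}

For small $h$, we have $h^{-2}V\ge1$ outside $U$. So Lemmas \ref{lem coercive} and \ref{lem estimate} show that the operator is Fredholm. They also show that its index is independent of $h$, of the connections and of terms of order zero in $D$, and is constant along adapted families. Two adapted metrics $g_0$ and $g_1$ are joined by the paths $g_0^{ru}$, $((1-r)g_0+rg_1)^u$ and $g_1^{(1-r)u}$. These are adapted for large $u$, by \eqref{eq Cheeger}. This proves independence of the metric. Part (a) follows by choosing one metric adapted to all $\psi_r$.

For part (b), note first that the operator is invertible if $B_\psi=\emptyset$, since Lemma \ref{lem estimate} then applies to the empty set. In general, we use a variant of the relative index argument in \cite{Bunke}. Choose $\phi\colon U\to[0,1]$ with cocompact support, equal to $1$ on an open set $U_1\supset B_\psi$. Choose metrics on $M$ and on $U$ that are adapted outside $U_1$, and small functions $h$. These data can be taken to agree near the support of $\phi$, by making $u$ and $h$ constant there. For $t\ge1$, consider $D+ith^{-2}c(v)$ on both manifolds. Let $P_t$ be the direct sum of the operator on $M$ and minus the operator on $U$, with the grading on $U$ reversed. We must show that $P_t$ has index zero.

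By Lemma \ref{lem estimate}, we have $P_t^2\ge tV_1$, where $V_1\ge1$ outside the two copies of $U_1$, and $V_1\ge-C$ everywhere, for some $C\ge1$. Since $P_t^2\ge0$, also $P_t^2\ge tV_1/(2C)$. Let $\varsigma$ interchange the two copies of the support of $\phi$. Then $\phi\varsigma$ is odd and relatively compact, and
\[
\bigl(P_t+\sqrt t\,\phi\varsigma\bigr)^2\ge\frac{tV_1}{2C}+t\phi^2-\sqrt t\,|d\phi|\ge\frac t{2C}-\sqrt t\,\sup|d\phi| .
\]
This is positive for large $t$, which proves part (b).

For part (c), let $h\le1$ and $|dh|\le1$, and put $f=h^{-2}$. Then $f\ge1$ and $|df|\le2f^2$. So, for a constant $C$,
\[
(P_0+ifc(v))^2\ge f^2|v|^2-Cf-|df||v|\ge f^2\bigl(|v|^2-2|v|-C\bigr).
\]
Hence the linear path from a small $h$ to the constant $1$ gives a coercive family. \hfill$\square$

\section{Flag bundles and shifts}\label{sec flag}

\subsection{Quantising fibred products}

Let $H$ be a compact Lie group, and $\mathcal P\to M$ a $G$-equivariant principal $H$-bundle with a connection. Let $F$ be a compact, even-dimensional, $H$-equivariant $\Spinc$-manifold, whose Dirac operator $D_F$ has a purely even kernel. Give
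\[
\pi\colon\mathcal X:=\mathcal P\times_HF\to M
\]
the product $\Spinc$-structure, and suppose that $E=\mathcal P\times_H\ker D_F$.

\begin{proposition}\label{prop fibre}
If $Z_\psi$ is cocompact, then $\ind(\mathcal X,\psi\circ\pi)=\ind(M,E,\psi)$.
\end{proposition}
\begin{proof}
The vector field of $\psi\circ\pi$ is $\tilde v+u$, where $\tilde v$ is the horizontal lift of $v=v_\psi$, and $u$ is vertical. By Proposition \ref{prop index}(b), we may replace $M$ by a neighbourhood of $Z_\psi$ with cocompact closure. Give it a complete metric that dominates the original one. Then $|u|$ is bounded, and $|v|$ has a positive lower bound outside a cocompact set. After shrinking the metric of $F$ by a constant, we have $|u|\le|v|/2$ outside that set.

Apply \eqref{eq Bochner} on $\mathcal X$ to $w_r=\tilde v+ru$. On invariant sections, $\nabla_{w_r}$ is the sum of an endomorphism and $-(1-r)\nabla_u$. Also, $2f|\nabla_us||s|\le|\nabla s|^2+f^2|u|^2|s|^2$. Hence
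\[
(D_{\mathcal X}+ifc(w_r))^2\ge f^2\bigl(|v|^2-|u|^2\bigr)-C(1+f+|df|),
\]
for a continuous function $C$ on $M$ that is independent of $r$ and $f$. This family is coercive if $f=h^{-2}$, for a small function $h$ on $M$. It remains so if a fixed endomorphism is added. By Lemma \ref{lem coercive}, we may therefore delete $u$, and replace $D_{\mathcal X}$ by the sum of the horizontal Dirac operator $D_{\mathrm{hor}}$ and the fibrewise operator $D_F$.

Parallel transport acts on the fibres through $H$. So, in the graded tensor product, $D_F$ anticommutes with $D_{\mathrm{hor}}+ifc(\tilde v)$. The kernel of their sum is thus the kernel of the latter operator on sections with values in $\ker D_F$. There it equals the operator $D+ifc(v)$ on $\cS\otimes E$.
\end{proof}

\begin{proposition}\label{prop shift}
Let $\mu_{\mathcal X}=\mu\circ\pi+\varphi$ be a momentum map for the $\Spinc$-structure on $\mathcal X$. Let $\kappa'\geq\kappa$ be a continuous function on $M$ with $\|\varphi\|\le\kappa'$. Suppose Definition \ref{def tame} holds with $\kappa'$ in place of $\kappa$. Then $Q(\mathcal X)^G$ is defined, and equals $Q(M,E)^G$.
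\end{proposition}
\begin{proof}
Set $\psi_r=(\mu\circ\pi+r\varphi)^\sharp$. Let $x\in Z_{\psi_r}$ and $\beta=\psi_r(x)$. By \eqref{eq kappa},
\[
\dd(x,\beta)\ge\langle\mu_{\mathcal X}(x),\beta\rangle-\tau(\beta|\kg)\ge|\beta|\bigl(|\beta|-(n+1)\kappa'\bigr).
\]
So all $B_{\psi_r}$ lie over the cocompact set $Y=\{\|\mu\|\le(n+2)\kappa'\}$. Hence $Q(\mathcal X)^G=\ind(\mathcal X,\psi_0)$.

Both $\pi(B_{\psi_0})$ and $B_{\mu^\sharp}$ lie in $Y\cap Z$. In a locally compact Hausdorff space with compact components, every compact set lies in a compact open set. Applying this to $Z/G$, we find an open set $U\supset Y\cap Z$ such that $U\cap Z$ is cocompact. Restrict both indices to $U$ by Proposition \ref{prop index}(b), and apply Proposition \ref{prop fibre}.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{sec proof main}

Take $H=\mathrm O(n)\times\mathrm U(\ell)$, let $\mathcal P$ be the frame bundle of $\kg_M$ and $E$, and let $F=\PP(\C^n)\times\PP(\C^\ell)$. The kernel of $D_F$ is the cohomology of $\mathcal O\boxtimes\mathcal O(1)$, which is $\C^\ell$ in degree zero. By \eqref{eq mu hat}, Proposition \ref{prop shift} applies with a constant multiple $\kappa'$ of $\kappa$. So $Q(M,E)^G=Q(\hM)^G$, and $\hM_0$ is compact.

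Let $\beta$ fix $x=(m,[z],[e])\in\hM$. Let $w_1,\dots,w_n$ be its weights on $\kg_\C$, and let $w$ be its weight on $[z]$. The $w_j$ are symmetric about zero, and $|w-w_j|+|w+w_j|\ge2|w_j|$. Therefore
\[
\tau\bigl(\beta|T_{[z]}\PP(\kg_\C)\bigr)=\sum_j|w-w_j|\ge\sum_j|w_j|=2\tau(\beta|\kg).
\]
This compensates for the negative term in \eqref{eq d}:
\begin{equation}\label{eq key}
\dd(x,\beta)\ge\langle\widehat\mu(x),\beta\rangle+\tfrac12\tau(\beta|T_mM).
\end{equation}
For $\beta=\widehat\mu^\sharp(x)$, the right hand side is at least $\|\widehat\mu(x)\|^2$. So the set of essential zeros on $\hM$ is $\widehat\mu^{-1}(0)$, and Proposition \ref{prop index}(b) gives $Q(\hM)^G=Q(\hM_0)$. The statement about regular values follows from Lemma \ref{lem regular}.

It remains to construct $\hM_\varepsilon$, which plays the role of the shift desingularisation in \cite{MS,PV}. Suppose that $\kg$ acts faithfully on each component of $M$. Then $\kg_m$ acts faithfully on $T_mM$. Let $\mathcal P'$ be the oriented orthonormal frame bundle of $TM\oplus\R e_0$. Give it the sum of the Levi--Civita connection and the one-form $w\mapsto w\wedge e_0$. For $p\in\mathcal P'$, evaluating the connection form on the vector fields generated by $\kg$ gives a linear map
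\[
\theta_p\colon\kg\to\mathfrak{so}(\dim M+1).
\]
It is injective, because $\theta_p(X)$ determines $X^M_m$ and $(\nabla X^M)_m$. Let $T<\mathrm{SO}(\dim M+1)$ be a maximal torus. For $\varepsilon\in\kt^*$, extended by zero on $\kt^\perp$, define
\[
\nu_\varepsilon\colon\hM\times_M(\mathcal P'/T)\to\kg^*,\qquad\nu_\varepsilon(x,pT)=\widehat\mu(x)+\varepsilon\circ\theta_p .
\]
Give the fibres of $\mathcal P'/T$ the $\Spinc$-structure of an invariant K\"ahler structure. Their Dirac kernel consists of the constants. By Proposition \ref{prop fibre}, $Q(\hM_0)$ is the index of $\nu_0^\sharp$ near $\nu_0^{-1}(0)$.

If $\beta$ has weights $a_j$ on the holomorphic tangent space of the new fibre, then this fibre adds $\frac12\sum_j(a_j+|a_j|)\ge0$ to $\dd$. So by \eqref{eq key}, Lemma \ref{lem perturb} applies. With $U$ as in that lemma, set
\[
\hM_\varepsilon:=\bigl(\nu_\varepsilon^{-1}(0)\cap U\bigr)/G .
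\]
The map $(k,\varepsilon)\mapsto\Ad^*(k)\varepsilon$ is a submersion for regular $\varepsilon$, and $\theta_p$ is injective. So $(x,pT,\varepsilon)\mapsto\nu_\varepsilon(x,pT)$ is a submersion for such $\varepsilon$. By Sard's theorem, $0$ is a regular value of $\nu_\varepsilon$ for almost all $\varepsilon$. The action on the zero set is then locally free, since $\nu_\varepsilon$ is a linear combination of momentum maps of line bundles. Lemma \ref{lem regular} completes the proof. \hfill$\square$

\subsection{Proof of Theorem \ref{thm reductive}}\label{sec proof reductive}

Take $\mathcal P=G\times N$, $H=K$ and $F=\Omega$. Give $\Omega$ the invariant complex structure whose $\Spinc$-momentum map is $\eta\mapsto-\eta$. The kernel of $D_F$ consists of the constants. The tangent space of $\mathcal X=G\times_K(N\times\Omega)$ at $[e,x,\eta]$ is $\kp\oplus T_xN\oplus T_\eta\Omega$. To the induced connection on the determinant line bundle, add the one-form that is $-2i\eta$ on $\kp$ and zero on the other summands. Then
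\[
\mu_{\mathcal X}[e,x,\eta]=\mu(x)-\eta ,
\]
so $\mathcal X_0=M_\Omega$. By Lemma \ref{lem tame}(b), Proposition \ref{prop shift} applies with a constant $\kappa'$. It remains to show that the essential zeros on $\mathcal X$ lie in $\mu_{\mathcal X}^{-1}(0)$.

Identify $\ku^*$ with $\ku$. Put $\xi=\mu(x)$, and suppose that $\beta=\xi-\eta$ lies in $\kk_x\cap\ku_\eta$. Write $W=T_xM/(\kg\cdot x)$. We have $\tau(\beta|T_\eta\Omega)=\tau(\beta|\ku)=\tau(\beta|\kg)$, and $\kk_x\subset\ku_\xi$. Hence
\begin{equation}\label{eq three}
\dd=\bigl(|\beta|^2-\tfrac12\tau(\beta|\ku_\xi)\bigr)+\tfrac12\tau(\beta|\ku_\xi/\kk_x)+\tfrac12\tau(\beta|W).
\end{equation}

The first term is nonnegative by the `magical inequality' of Paradan and Vergne \cite{PV}, applied to $\ku$. We include the argument. The elements $\beta$, $\eta$ and $\xi$ lie in the Cartan subalgebra $\ku_\eta$. Let $\kl=[\ku_\xi,\ku_\xi]$, and let $\eta'$ be the projection of $\eta$ to $\kl$. The projection of $\beta$ is then $-\eta'$. Let $\rho'$ be half the sum of the roots of $\kl$ that are positive on $\eta$. Since $\eta$ is regular and integral, $\eta'-\rho'$ is dominant. So
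\[
\tfrac12\tau(\beta|\ku_\xi)=(\rho',\eta')\le|\eta'|^2\le|\beta|^2 .
\]

If $\dd\le0$, then all three terms in \eqref{eq three} vanish. By the first, $\beta=-\eta'$ is a regular element of $\kl$, so $[\beta,\kl]$ generates $\kl$. By the second, $[\beta,\kl]\subset\kk_x$, so $\kl\subset\kk_x$. By the third, the kernel of the action of $\kk_x$ on $W$ contains $\beta$. Being an ideal, it contains $\kl$. Thus the semisimple algebra $\kl$ fixes a slice at $x$. By the hypothesis on stabilisers, $\kl=0$, and hence $\beta=0$. This proves that $Q(M)^G=Q(M_\Omega)$.

Finally, suppose that $\kg_m=0$ on a dense set. If $\mu(x)=\eta\in\Omega$, then $\kk_x\subset\ku_\eta$ is Abelian. So $\dd=\frac12\tau(\beta|W)>0$ for $0\ne\beta\in\kk_x$. Hence Lemma \ref{lem perturb} applies to
\[
\nu_\varepsilon[e,x,k\rho]=\mu(x)-k(\rho+\varepsilon),
\]
where $k$ lies in the adjoint group of $\ku$. Since $\mu|_N$ is proper, the whole zero set lies in $U$ for small $\varepsilon$. By Sard's theorem, $0$ is a regular value of $\nu_\varepsilon|_{N\times\Omega}$ for almost all small $\varepsilon$. For $\beta\in\kk$, the function $\langle\nu_\varepsilon,\beta\rangle$ on $N\times\Omega$ is critical at the fixed points of $\beta$. So the action on the zero set is locally free, and Lemma \ref{lem regular} applies. \hfill$\square$

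\part{Cocompact actions}

\section{The results on cocompact actions}\label{sec cocpt}

Let $\omega$ be a symplectic form on $M$. Let $L_\omega$ be a line bundle with curvature $-i\omega$, and put $\Phi=\mu^{L_\omega}$, so that $d\Phi_X=\omega(X^M,\cdot)$. A compatible almost complex structure defines the spinor bundle $\bigwedge T^{1,0}M\otimes L_\omega$. In the Hamiltonian setting, $M_0$ denotes $\Phi^{-1}(0)/G$, and
\[
Q(M,\omega)^G:=\ind(M,\Phi^\sharp),\qquad Q(M_0,\omega_0):=\ind(U,\Phi^\sharp).
\]
Here $U$ is a neighbourhood of $\Phi^{-1}(0)$ as in Lemma \ref{lem tube}. If $0$ is a regular value, then $Q(M_0,\omega_0)$ is the usual Riemann--Roch number of the symplectic quotient, by Lemma \ref{lem regular}.

If $M/G$ is compact, then $\ind(M,\psi)$ is independent of $\psi$. Taking $\psi=0$, we see that $Q(M,\omega)^G$ is the invariant index of \cite{MZ}. By Bunke's appendix to that paper, it is the image of Landsman's quantisation in $K_0(C^*G)$ under the map induced by the trivial representation. So \eqref{eq Landsman} is the conjecture of \cite{HL,Landsman}.

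\begin{theorem}\label{thm rigid}
Consider a proper, cocompact Hamiltonian action of a unimodular Lie group $G$. If the equivariant momentum map takes the value $0$, then $G^0$ is compact.
\end{theorem}

Hochs and Landsman observed that $G$ is discrete if a proper, cocompact Hamiltonian action is locally free everywhere; see Remark 2.2 in \cite{HL}.

\begin{theorem}[Landsman's conjecture]\label{thm Landsman}
Consider prequantised, proper, cocompact Hamiltonian actions of a unimodular Lie group $G$.
\begin{enumerate}
\item[(a)] If $M_0\ne\emptyset$, then $Q(M,\omega)^G=Q(M_0,\omega_0)$.
\item[(b)] Let $G$ be connected. There is such an action with $M_0=\emptyset$ and $Q(M,\omega)^G\ne0$ if and only if $G$ is noncompact, $\kg$ is reductive, and the Lie algebra of some compact torus in $G$ is a Cartan subalgebra.
\end{enumerate}
\end{theorem}

\section{Compact normal subgroups}\label{sec cocpt proofs}

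Let $C$ be the largest compact, connected normal subgroup of $G^0$. It is normal in $G$. Let $\Phi_\kc\colon M\to\kc^*$ be the restriction of $\Phi$ to $\kc$. In this section, $M/G$ is compact.

\subsection{Proof of Theorem \ref{thm rigid}}

\begin{lemma}\label{lem semisimple}
If $\Phi_\kc$ has a zero, then $\kg/\kc$ is semisimple, and $\kg$ is reductive.
\end{lemma}
\begin{proof}
Let $S$ be the set of points of $\Phi_\kc^{-1}(0)$ where the pair $(\dim C_m,\#\pi_0(C_m))$ is lexicographically maximal. By the slice theorem and cocompactness, the maximum is attained, $S$ is closed, and $S$ is locally the part of $\Phi_\kc^{-1}(0)$ of a single $C$-orbit type. By Theorem 2.1 in \cite{SL}, such a part is a manifold, and $\omega$ descends to a symplectic form on its quotient by $C$. Let $M'$ be the union of the components of $S/C$ of one dimension $2k$ that occurs. The unimodular group $G'=G/C$ acts properly and cocompactly on $M'$, with momentum map induced by $\Phi$.

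Suppose the radical of $G'$ is nontrivial. The closure $A$ of the last nontrivial term of its derived series is connected, Abelian and normal in $G'$. Its maximal torus is trivial, by maximality of $C$. So $A$ is a vector group, and acts freely on $M'$. An invariant metric gives a $G'$-equivariant connection form $\theta$ for this action of $A$.

The closed form $\omega'=\omega+d\langle\Phi,\theta\rangle$ has the tangent spaces of the $A$-orbits in its kernel. So $(\omega')^k=0$, and $\omega^k=\omega^k-(\omega')^k$ is the differential of an invariant form. By unimodularity, $\int_{M'/G'}\omega^k=0$. This is impossible for a volume form.

So $\kg/\kc$ is semisimple, and the radical of $\kg$ is the centre of $\kc$. That centre is central in $\kg$, because a connected group acts trivially on a normal torus.
\end{proof}

Now suppose $\Phi(m_0)=0$. By Lemma \ref{lem semisimple}, we have $\kg=\kc\oplus\ks$, where $\ks$ is the sum of the simple ideals not contained in $\kc$. This ideal and its Killing form $B$ are $\Ad(G)$-invariant. Let $\zeta(m)\in\ks$ be dual to $\Phi(m)|_\ks$ under $B$, and consider the invariant function $q=B(\zeta,\zeta)$.

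By cocompactness, $q$ has a maximum at some point $m$. There $0=dq=2\omega(\zeta(m)^M,\cdot)$, so $\zeta(m)\in\kg_m$. Since $G_m$ is compact, $\ad\zeta(m)$ has imaginary eigenvalues. Hence $q(m)\le0$, and so $q\le0$ on all of $M$.

The projection of $\kg_{m_0}$ to $\ks$ lies in the compact part of a Cartan decomposition $\ks=\kk\oplus\kp$. For $Y\in\kp$, the functional $B(Y,\cdot)$, extended by zero on $\kc$, annihilates $\kg_{m_0}$. The image of $d_{m_0}\Phi$ is the annihilator of $\kg_{m_0}$, so this functional equals $d_{m_0}\Phi(w)$ for some $w$. Along a curve through $m_0$ with velocity $w$, we have $q=t^2B(Y,Y)+o(t^2)$. Since $B$ is positive definite on $\kp$, it follows that $\kp=0$. By Weyl's theorem, $\ks$ then generates a compact normal subgroup. So $\ks=0$, and $G^0=C$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm Landsman}}

Let $\beta\in\kg_m$, with weights $a_j$ on $T_m^{1,0}M$. The Hessian of $\Phi_\beta$ at $m$ is $-a_j$ times the metric on the $j$th complex line. We also have $\langle\mu(m),\beta\rangle=\langle\Phi(m),\beta\rangle+\frac12\sum_ja_j$. Therefore
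\begin{equation}\label{eq d sympl}
\dd(m,\beta)=\langle\Phi(m),\beta\rangle+\tau(\beta|T^-_m)-\tau(\beta|\kg),
\end{equation}
where $T_m^-$ is the sum of the negative eigenspaces of the Hessian.

By averaging over $C$, we may assume that the inner products on $\kg$ are $\Ad(C)$-invariant. Let $\psi\colon M\to\kc$ be dual to $\Phi_\kc$.

\begin{lemma}\label{lem Hessian}
One has $B_\psi=\Phi_\kc^{-1}(0)$.
\end{lemma}
\begin{proof}
Let $m\in Z_\psi$ and $\beta=\psi(m)$. For $X\in\kc$,
\[
\frac{d^2}{dt^2}\Big|_{t=0}\Phi_\beta(\exp(tX)m)=(\beta,[X,[X,\beta]])_m=-|[X,\beta]|_m^2 .
\]
So $[\beta,\kc]$ embeds into $T_mM$ as a subspace on which the Hessian is negative definite. Its projection to $T_m^-$ is injective and commutes with $\beta$. Since $\beta$ acts trivially on $\kg/\kc$, we get $\tau(\beta|T_m^-)\ge\tau(\beta|\kc)=\tau(\beta|\kg)$. By \eqref{eq d sympl}, $\dd(m,\beta)\ge|\beta|^2$.
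\end{proof}

If $M_0\ne\emptyset$, then $\kc=\kg$ by Theorem \ref{thm rigid}. So part (a) follows from Lemma \ref{lem Hessian} and Proposition \ref{prop index}(b).

Now let $G$ be connected, $M_0=\emptyset$ and $Q(M,\omega)^G\ne0$. By Lemma \ref{lem Hessian}, $\Phi_\kc$ has a zero. So $G\ne C$, and $\kg$ is reductive by Lemma \ref{lem semisimple}. Write $M=G\times_KN$, and let $T<K$ be a maximal torus. Proposition \ref{prop fibre}, with $F=K/T$, shows that $\ind(G\times_TN,0)\ne0$. Suppose some $Y\in\kg\setminus\kt$ were fixed by $T$. Then the map $[g,x]\mapsto\Ad(g)Y$ would induce a vector field on $G\times_TN$ without zeros, and this index would vanish. So $\kt$ is a Cartan subalgebra.

Conversely, let $G$ be as in part (b), with torus $T$. Let $\kp\neq0$ be the sum of the noncompact root spaces, and $\kk$ the sum of $\kt$ and the compact ones. Fix an invariant form on $\kg$ that is positive on $\kk$ and negative on $\kp$. Choose one root $\alpha$ from each pair of opposite noncompact roots, such that the sum $\xi$ of the chosen roots has maximal length. Then $|\xi-2\alpha|\le|\xi|$, so $(\xi,\alpha)>0$, for each chosen $\alpha$. Hence $\xi\ne0$ and $\kg_\xi\subset\kk$, and the connected subgroup $H$ with Lie algebra $\kg_\xi$ is compact.

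Let $\beta\in\kt$ be dual to $\xi$, and let $\kp^\pm\subset\kp_\C$ be its positive and negative weight spaces. The group $H$ acts on $\det\kp^+$ with weight $\xi$. So $M=G/H$, with the Kirillov--Kostant form of $\xi$, is prequantised by $G\times_H\det\kp^+$, and $M_0=\emptyset$. As in Lemma \ref{lem Hessian}, the Hessian of $\Phi_\beta$ at $eH$ is positive on $\kp$ and negative on $\kk/\kh$. So $T^{1,0}_{eH}M=\kp^-\oplus V$, where $\beta$ has positive weights on $V$. The space of invariant spinors is
\[
\bigl(\det\kp^+\otimes\textstyle\bigwedge\kp^-\otimes\bigwedge V\bigr)^H .
\]
The only vectors of weight zero in this tensor product are those in $\det\kp^+\otimes\det\kp^-$, and these are invariant. Hence $Q(M,\omega)^G=(-1)^{\dim\kp/2}$. \hfill$\square$

\medskip
The simplest case is the hyperbolic plane, prequantised by its canonical bundle. The only invariant spinor, up to scale, is the area form, so the index is $-1$.

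\section{Applications and examples}\label{sec examples}

We now allow $M/G$ to be noncompact again.

\subsection{The need for a shift}\label{sec shift needed}

We finish the proof of Theorem \ref{thm no shift}(b). Let $T<G$ be a circle that acts nontrivially on $\kg$. Choose a $T$-invariant inner product, and write $\kg=\kt\oplus\kq\oplus\kr$ orthogonally, where $\kt\oplus\kq=\kg^T$. Give $\kr$ the complex structure with positive weights, and let $2\lambda\ne0$ be their sum. The manifold $M=G\times_T\kq^*$ has a spinor bundle with fibre $\bigwedge\kr\otimes\bigwedge\kq_\C$. Add to the homogeneous connection on its determinant line bundle the one-form given at $[e,\xi]$ by $2i\xi$ on the orbit directions. Then $\mu[e,\xi]=\lambda+\xi$. So $M_0=\emptyset$ and $Z=G/T$, and the data are tame.

Invariant spinors are functions on $\kq^*$ with values in $(\bigwedge\kr\otimes\bigwedge\kq_\C)^T=\bigwedge\kq_\C$. By Proposition \ref{prop index}(c), $Q(M)^G$ is the index of the oscillator in the proof of Lemma \ref{lem regular}. So $Q(M)^G=1$, while $Q(M_0)=0$.

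\subsection{The conjecture of Hochs and Mathai}

Conjecture 1.2 in \cite{HM1} asserts \eqref{eq Landsman} whenever $0$ is a regular value of $\Phi$ and $Z_{\Phi^\sharp}$ is cocompact.

\begin{theorem}\label{thm counter}
There is a connected, prequantised, proper Hamiltonian $\mathrm{SL}(2,\R)$-manifold $M$ of dimension six, with a complete compatible metric and the following properties. The set $Z_{\Phi^\sharp}$ consists of two orbits. Zero is a regular value of $\Phi$, and $\Phi^{-1}(0)$ is a single free orbit. Furthermore,
\[
Q(M,\omega)^G=2,\qquad Q(M_0,\omega_0)=1 .
\]
\end{theorem}
\begin{proof}
Let $\beta$ generate $K=\mathrm{SO}(2)$ with period $2\pi$. Its weights on $\kg_\C$ are $0$ and $\pm2$. Write $\eta\in\kg^*$ as $(x,z)\in\R\times\C$, where $x=\langle\eta,\beta\rangle$ and $x^2-|z|^2$ is invariant. On the cone $x>|z|$, set
\[
\xi=\sqrt{x^2-|z|^2},\qquad\varphi=(3\xi-x)/2 .
\]
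Let $G$ act on $T^*G=G\times\kg^*$ by left multiplication, so $\Phi(g,\eta)=\Ad^*(g)\eta$. The element $\beta_\eta=d_\eta\xi\in\kg$ is conjugate to $\beta$. The Hamiltonian flow of $\varphi$ is
\[
(g,\eta)\mapsto\bigl(g\exp(3t\beta_\eta/2)\exp(-t\beta/2),\ \Ad^*(\exp(t\beta/2))\eta\bigr).
\]
It has period $2\pi$, since $\exp(\pi\beta_\eta)=\exp(\pi\beta)=-1$. It rotates $z$ with speed one, and for $z=0$ it maps $g$ to $g\exp(t\beta)$. So it is a free circle action that commutes with $G$. It preserves the canonical one-form, because $\varphi$ is homogeneous of degree one.

The set $\{\varphi\ge1\}$ is convex, and it is closed in $\kg^*$ since $\xi\ge\varphi$. Let $M$ be the symplectic cut \cite{Lerman} obtained by removing $\{\varphi>1\}$ from $T^*G$, and dividing $\{\varphi=1\}$ by the circle. Near the cut, $M$ is the reduction of $T^*G\times\C$ at $\varphi+|w|^2/2=1$, where $w$ is the coordinate on $\C$. The level is an integer, so the prequantum line bundle descends. The manifold $M$ is connected, the action is proper, and $M$ equals $T^*G$ near $\Phi^{-1}(0)$. So $M_0$ is a point, and it contributes $1$ to the index.

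The action is free, except on the orbit of $m=[e,(1,0)]$, whose stabiliser is $K$. For any metric on $\kg_M$, the element $\Phi^\sharp(m)$ is a positive multiple of $\beta$. So $Z_{\Phi^\sharp}=\Phi^{-1}(0)\cup G\cdot m$.

The weight of $\beta$ on $(L_\omega)_m$ is $1$. We have $T_mM=\kg\cdot m\oplus W$, with $W=\ker d_m\Phi$ the symplectic complement. The Hessian of $\Phi_\beta$ is positive on $\kg\cdot m$, so the weight there is $-2$. The space $W\cong T_mM/(\kg\cdot m)$ has coordinates $z$ and $w$, and $\beta$ rotates both with speed one. On $W$, the Hessian of $\Phi_\beta$ equals that of the invariant function
\[
\xi=\varphi+(x-\xi)/2=1-|w|^2/2+|z|^2/4+\cdots .
\]
So the weights on $W$ are $1$ and $-1$.

By Proposition \ref{prop index}, the contribution of $G\cdot m$ can be computed on $G\times_KW$, with the map $[g,y]\mapsto\Ad(g)\beta$ and the Euclidean Dirac operator of $W$. Consider a complex line of weight $a=\pm1$. The eigenfunctions of $-\Delta+|y|^2$ on it have eigenvalues $2(1+j+k)$ and weights $j-k$, for $j,k\ge0$. By \eqref{eq Bochner}, the square of the deformed Dirac operator has eigenvalues $2+4k+2a$ in degree zero, and $2+4k-2a$ in degree one. Its graded kernel therefore has character $\sum_{j\ge0}t^j$ if $a=-1$, and $-\sum_{j\ge1}t^j$ if $a=1$. The contribution of $G\cdot m$ is the constant term of
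\[
t\,(1-t^{-2})\cdot\frac1{1-t}\cdot\frac{-t}{1-t}=\frac{1+t}{1-t},
\]
which is $1$. Hence $Q(M,\omega)^G=2$.

Finally, start with any compatible metric, and let $u$ be a smooth function that is proper on $M/G$. Choose a smooth function $\lambda\ge\max(1,|du|)$ that equals $1$ where $|du|\le\frac12$. Multiply lengths by $\lambda$ along $\grad u$, and by $\lambda^{-1}$ along $J\grad u$. The new metric is compatible with $\omega$ and satisfies $|du|\le1$, so it is complete.
\end{proof}

In this example, \eqref{eq d sympl} gives $\dd(m,\beta)=1+1-2=0$. So zeros with $\dd=0$ cannot be left out of $B_\psi$ in Proposition \ref{prop index}.

\end{document}
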